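# The $\partial\bar\partial$-Lemma and deformations in the large of Kähler manifolds with vanishing first Chern class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study limits of compact Kähler manifolds by comparing Bott-Chern and Dolbeault cohomology over the base of a family. We prove that every deformation in the large of a compact Kähler manifold with vanishing first Chern class lies in class $\mathcal C$ of Fujiki, and hence satisfies the $\partial\bar\partial$-Lemma. Over a disc, all but countably many fibres of such a family are Kähler. As an application, every deformation in the large of an irreducible holomorphic symplectic manifold is bimeromorphic to an irreducible holomorphic symplectic manifold.

## Introduction

D. Angella and A. Tomassini showed in [AT1, AT2] that the failure of the $\partial\bar\partial$-Lemma is a finite-dimensional defect, measured by exact sequences relating Bott-Chern and Dolbeault cohomology. On a compact complex manifold one has
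$$\sum_{p+q=k}\left(h^{p,q}_{BC}+h^{p,q}_{A}\right)\;\ge\;2\,b_k ,\tag{1}$$
with equality for all $k$ exactly when the $\partial\bar\partial$-Lemma holds. By semicontinuity, the $\partial\bar\partial$-Lemma is therefore open under deformations. It is not closed [AK], and neither is the Kähler property [Hi].

Two conjectures describe what should survive. J.-P. Demailly and M. Păun conjectured that, if one fibre of a family over an irreducible base is Kähler, then so are all fibres outside a countable union of proper analytic subsets [DP, Conjecture 5.1]. The second conjecture, studied especially by D. Popovici [P2], predicts that the central fibre of a family over a disc is in class $\mathcal C$ when the other fibres are Kähler.

Both hold for surfaces, see [S2] for K3 surfaces, and for tori, by F. Catanese [Ca]. Limits of projective manifolds are Moishezon, by work of Popovici, D. Barlet, and S. Rao and I-H. Tsai [P2, P4, Ba, RT]. For limits of irreducible holomorphic symplectic (IHS) manifolds, the results known to us need further hypotheses. A. Perego [Pe] assumes that the limit is holomorphic symplectic and satisfies the $\partial\bar\partial$-Lemma. A. Soldatenkov and M. Verbitsky [SV] treat degenerate twistor deformations, and K. Liu and Y. Shen [LS] treat limits with bounded periods.

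We prove both conjectures, over a disc, for all Kähler manifolds with $c_1=0$ in real cohomology. A single Kähler fibre suffices, and nothing is assumed about the other fibres or their periods.

**Theorem 1 (see Theorem 4.3).** *Consider a family of compact complex manifolds over a disc, one of whose fibres is Kähler with $c_1=0$. Then every fibre is in class $\mathcal C$ and has torsion canonical bundle, and all but countably many fibres are Kähler.*

The conclusion propagates to arbitrary bases.

**Theorem 2 (see Theorem 4.4).** *Every deformation in the large of a compact Kähler manifold $X$ with $c_1=0$ is in class $\mathcal C$. It satisfies the $\partial\bar\partial$-Lemma, attains equality in (1), and has the same Hodge, Bott-Chern and Aeppli numbers as $X$.*

**Theorem 3 (see Corollary 4.5).** *Every deformation in the large of an IHS manifold is bimeromorphic to an IHS manifold.*

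We compare Bott-Chern and Dolbeault cohomology over the base of a family, through an exact sequence resembling those in [AT2]. The mass of a closed positive $(1,1)$-current with respect to a Gauduchon metric is a Bott-Chern invariant. Where the $\partial\bar\partial$-Lemma holds, it is a function of the de Rham class. Since Dolbeault cohomology is coherent in families, this function can only acquire a pole of finite order at a limit, and the pole disappears after averaging over circles (Theorem 2.1).

The use of Gauduchon masses in limit problems is due to Popovici and Barlet [P2, Ba]. Comparing a limit with a Kähler manifold having the same periods is classical for K3 surfaces, and is used in [Hu, Pe]. The hypothesis $c_1=0$ enters only in Section 4. We do not obtain the two conjectures for arbitrary Kähler manifolds.

## 1. Preliminaries and notation

### 1.1. Families and cohomologies

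A *family* is a proper holomorphic submersion $\pi\colon\mathcal X\to B$ with connected fibres $X_t$. We write $n=\dim X_t$ and assume $n\geq 2$. Two manifolds are *deformations in the large* of each other if they are joined by a finite chain of families over connected complex spaces.

Over a disc $\Delta$, we fix a differentiable trivialization $\mathcal X\simeq M\times\Delta$, and identify the cohomology of each fibre with that of $M$. By Kodaira and Spencer, a Kähler form on one fibre extends to a smooth family of Kähler forms on nearby fibres. We also fix Hermitian metrics $\gamma_t$, smooth in $t$, with $\partial\bar\partial\gamma_t^{n-1}=0$; see [P2]. The *mass* of a real $(1,1)$-current $R$ on $X_t$ is
$$\mathbf m_t(R):=\int_{X_t}R\wedge\gamma_t^{n-1}.$$
For closed $R$, it depends only on the Bott-Chern class.

The comparison of cohomologies that we need is the exact sequence
$$H^{0,1}_{\bar\partial}(X)\xrightarrow{\ \xi\,\mapsto\,\partial\xi+\bar\partial\bar\xi\ }H^{1,1}_{BC}(X;\mathbb R)\longrightarrow H^2(X;\mathbb R)\longrightarrow H^{0,2}_{\bar\partial}(X).\tag{2}$$
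Explicitly, if $\beta$ is a closed real $2$-form and $\beta^{0,2}=\bar\partial\xi$, then $\beta-d\xi-d\bar\xi$ has type $(1,1)$. Under the $\partial\bar\partial$-Lemma the middle arrow is injective.

### 1.2. Positivity

We use the standard theory of closed positive currents [De], and the following results.

**(A)** [F1, Va] Class $\mathcal C$ consists of the meromorphic images of compact Kähler manifolds. It contains the subvarieties of its members. It also contains every compact variety with a projective morphism, or a generically finite meromorphic map, to one of its members. A manifold in $\mathcal C$ becomes Kähler after finitely many blow-ups along submanifolds, and satisfies the $\partial\bar\partial$-Lemma [DGMS].

**(B)** [P1] A line bundle on a compact complex $m$-fold is big if it has a singular metric with curvature current $\Theta\ge0$ and $\int\Theta_{ac}^m>0$. Here $\Theta_{ac}$ is the absolutely continuous part.

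**(C)** [DP] A $(1,1)$-class $\alpha$ on a compact Kähler manifold is nef if $\int_V\alpha\wedge\omega^{p-1}\ge0$ for every Kähler form $\omega$ and every irreducible subvariety $V$, where $p=\dim V>0$.

**(D)** [DP, Theorem 0.9] In a family of Kähler manifolds over a disc, the Kähler cones are invariant under $\nabla^{1,1}$-parallel transport outside a countable set. Here a path of $(1,1)$-classes is *parallel* if its derivative lies in $H^{2,0}\oplus H^{0,2}$.

**(E)** [Pa] A $(1,1)$-class is nef if and only if its pull-back under a modification is nef.

**(F)** [CT, DP] A nef class $\alpha$ on a manifold $X$ in $\mathcal C$ is Kähler if $\int_V\alpha^{\dim V}>0$ for all irreducible subvarieties $V$ of positive dimension, including $X$.

**(G)** [S1] Let $E$ be a proper analytic subset of a complex manifold $X$, and let $O$ be an open set meeting each codimension-one component of $E$. Every meromorphic map from $(X\setminus E)\cup O$ to a compact Kähler manifold extends meromorphically to $X$.

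### 1.3. Manifolds with vanishing first Chern class

We call a manifold *split* if it is a product
$$T\times Y_1\times\dots\times Y_r\times Z .$$
Here $T$ is a complex torus, the $Y_i$ are IHS manifolds (K3 surfaces included), and $Z$ is a product of simply connected Calabi-Yau manifolds of dimension at least $3$ with full special unitary holonomy. The factors $T$ and $Z$ may be points. Note that $H^{2,0}(Z)=0$.

Every compact Kähler manifold with $c_1=0$ has a split finite étale cover, and the projections of a split manifold onto its factors are unique up to order [Be].

Let $Y$ be IHS of dimension $2m$, with Beauville-Bogomolov form $q$. Then $\int_Yx^{2m}=c\,q(x)^m$ with $c>0$, and $\operatorname{Sym}^mH^2(Y;\mathbb C)\to H^{2m}(Y;\mathbb C)$ is injective [Bo]. Its period domain is $\{[x]: q(x)=0,\ q(x,\bar x)>0\}$. We use the Torelli theorem in the following form [Hu, Ve], see [Ma, Theorems 2.2 and 3.2].

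**(H)** On each connected component of the moduli space of marked IHS manifolds, the period map is a surjective local biholomorphism onto the period domain. Suppose that $Y$ and $Y'$ lie in the same component and have the same period. Then there is an effective cycle $\Gamma\subset Y\times Y'$ of dimension $\dim Y$, one component of which is the graph of a bimeromorphic map, such that $[\Gamma]^*\colon H^2(Y')\to H^2(Y)$ is the isomorphism given by the markings.

**Notation.** If $N$ is compact and connected with a nowhere vanishing holomorphic volume form $\Omega$, then $dV_N$ is the probability measure proportional to $\Omega\wedge\bar\Omega$. Bimeromorphic maps between such manifolds preserve these measures.

## 2. A bound on masses by means of the $\partial\bar\partial$-Lemma

Let $\pi\colon\mathcal X\to\Delta$ be any family, and let $U\subseteq\Delta$ be an open set of Kähler fibres. The sheaf $R^2\pi_*\mathcal O_{\mathcal X}$ is coherent. Let $D\subset\Delta$ be the support of its torsion, a discrete set.

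**Theorem 2.1.** *Let $a$ be a smooth map from a neighbourhood of $t_0\in\Delta$ to $H^2(M;\mathbb R)$. There are an integer $b\ge0$, with $b=0$ if $t_0\notin D$, and a smooth complex function $F$ near $t_0$, with the following property. If $t\in U\setminus\{t_0\}$ is close to $t_0$, and $R$ is a closed real $(1,1)$-current on $X_t$ of class $a(t)$, then*
$$\mathbf m_t(R)=\operatorname{Re}\frac{F(t)}{(t-t_0)^b}.\tag{3}$$

*Proof.* Assume $t_0=0$. Choose closed real $2$-forms $\beta_k$ on $\mathcal X$ whose classes form a basis of $H^2(M;\mathbb R)$, and write $a=\sum_k a_k[\beta_k]$. Taking $(0,2)$-parts gives the relative version of the last arrow of (2),
$$\mathcal O_\Delta\otimes H^2(M;\mathbb C)\longrightarrow R^2\pi_*\mathcal O_{\mathcal X}.$$
Let $\mathcal F$ be the preimage of the torsion subsheaf. It is saturated, hence a holomorphic sub-bundle. Over $U$ the Hodge numbers are locally constant, so $R^2\pi_*\mathcal O_{\mathcal X}$ is locally free and commutes with base change. Thus, for $t\in U$, the fibre $\mathcal F_t$ is the kernel of $H^2(M;\mathbb C)\to H^{0,2}_{\bar\partial}(X_t)$.

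Take a holomorphic frame $s_\nu=\sum_k s_{\nu k}(t)[\beta_k]$ of $\mathcal F$ near $0$. Let $t^b$ annihilate the torsion at $0$, with $b=0$ if there is none. Over a smaller disc there are smooth $(0,1)$-forms $\xi_\nu$ on the total space such that
$$t^b\sum_k s_{\nu k}(t)\,\beta_k^{0,2}=\bar\partial\xi_\nu .$$
Let $\sum_\nu c_\nu(t)s_\nu(t)$ be the orthogonal projection of $a(t)$ to $\mathcal F_t$, for a fixed inner product. The functions $c_\nu$ are smooth near $0$.

For $t$ and $R$ as in the statement, $a(t)$ belongs to $\mathcal F_t$. On $X_t$, put
$$\beta=\sum_k a_k(t)\beta_k,\qquad \xi=t^{-b}\sum_\nu c_\nu(t)\xi_\nu .$$
Then $\bar\partial\xi=\beta^{0,2}$, so $\beta-d\xi-d\bar\xi$ is a closed real $(1,1)$-form of class $a(t)$. By the $\partial\bar\partial$-Lemma it has the same Bott-Chern class as $R$, and hence the same mass. This gives (3), with
$$F(t)=t^b\sum_k a_k(t)\int_{X_t}\beta_k\wedge\gamma_t^{n-1}-2\sum_\nu c_\nu(t)\int_{X_t}d\xi_\nu\wedge\gamma_t^{n-1}.\qquad\square$$

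**Corollary 2.2.** *Let $U'\subseteq U$. For $t\in U'$ near $t_0$, let $R_t$ be a closed positive $(1,1)$-current of class $a(t)$. Assume one of the following:*

1. *$t_0\notin D$, and $t_0$ is an accumulation point of $U'$;*
2. *$U'$ is dense in a neighbourhood of $t_0$.*

*Then the masses $\mathbf m_{t_j}(R_{t_j})$ are bounded along some sequence $t_j\to t_0$ in $U'$.*

*Proof.* In the first case, the right-hand side of (3) is continuous at $t_0$.

In the second case, assume $t_0=0$. Write $F$ as a polynomial in $t,\bar t$ of degree less than $b$, plus $O(|t|^b)$. If $k+l<b$, then $t^{k-b}\bar t^{\,l}$ has mean zero on circles centred at $0$, because $k-l\neq b$. So the means of $\operatorname{Re}(F/t^b)$ on small circles are bounded by a constant $c$. Each such circle contains a point where this function is at most $c$. Arbitrarily near that point there is a point of $U'$ where it is at most $c+1$. $\square$

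## 3. Criteria for class $\mathcal C$ and for the Kähler property

### 3.1. Limits of meromorphic maps

Let $\mathcal X\to\Delta$ and $\mathcal A\to\Delta$ be families, with $0\in\Delta$; the fibres $A_t$ may have any dimension. Let $\kappa_t$ be a smooth family of Kähler forms on the $A_t$. Let $t_j\to0$, and let $f_j\colon X_{t_j}\dashrightarrow A_{t_j}$ be meromorphic maps. The closed positive current $\Xi_j:=f_j^*\kappa_{t_j}$ is smooth off the indeterminacy locus, and has no mass on it.

Near a point of $X_0$, we identify the fibres $X_t$ with a ball in $\mathbb C^n$ by holomorphic product coordinates on $\mathcal X$.

**Proposition 3.1.** *Suppose that the masses of the $\Xi_j$ are bounded. After passing to a subsequence, the $f_j$ converge locally uniformly, outside a proper analytic subset $E\subset X_0$, to a meromorphic map $f\colon X_0\dashrightarrow A_0$.*

*Proof.* ***[A local estimate].*** We may assume that $\Xi_j$ converges weakly to a closed positive current $\Xi$ on $X_0$. On each ball of a finite cover, we may also assume that $\Xi_j=i\partial\bar\partial u_j$, with $u_j\le0$ plurisubharmonic and $u_j\to u$ in $L^1$.

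The curvature of $\kappa_t$ is uniformly bounded near $t=0$. For a constant vector $v$, the section $df_j(v)$ of $f_j^*TA_{t_j}$ is holomorphic. Hence there is $K>0$, independent of $j$, such that
$$w_{j,v}:=\log|df_j(v)|^2+Ku_j\tag{4}$$
is plurisubharmonic or identically $-\infty$. This holds first off the indeterminacy locus, and then across it, since that locus has codimension at least $2$.

The integrals of $e^{w_{j,v}}\le|df_j(v)|^2$ are bounded by the mass. By the mean value inequality, on smaller balls,
$$|df_j|^2\le c\,e^{-Ku_j},\qquad 0\le\sum_k\frac{\partial^2u_j}{\partial z_k\partial\bar z_k}\le c\,e^{-Ku_j}.\tag{5}$$

***[Convergence].*** Fix $p>n$. By Skoda's theorem there is $\varepsilon>0$ such that $e^{-2pKu}$ is integrable near every point where the Lelong number of $\Xi$ is less than $\varepsilon$. By Siu's theorem, the remaining points form a proper analytic subset $E$.

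Near a point outside $E$, the functions $e^{-Ku_j}$ are bounded in $L^p$ for large $j$ [DK, Theorem 0.2]. By (5) and elliptic estimates, the $u_j$ are bounded in $W^{2,p}$, and hence in $L^\infty$. By (5) again, $|df_j|$ is uniformly bounded there. So the $f_j$ are holomorphic and uniformly Lipschitz near the point. A subsequence converges to a holomorphic map $f\colon X_0\setminus E\to A_0$, and $f^*\kappa_0=\Xi$ off $E$.

***[Extension].*** The current $\Xi':=\mathbf 1_{X_0\setminus E}\,\Xi$ is closed and positive. Its generic Lelong number along each divisorial component of $E$ is zero. On such a component, choose a smooth point $x$ of $E$ where the Lelong number vanishes. Write $\Xi'=i\partial\bar\partial u'$ near $x$, with $u'\le0$.

Let $v$ be a constant vector transverse to $E$ at $x$. As in (4), the function $w=\log|df(v)|^2+Ku'$ is plurisubharmonic or identically $-\infty$ off $E$. Consider small discs parallel to $v$ and centred on $E$.

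By Fubini's theorem, $f$ has finite area on almost every such punctured disc. It therefore extends holomorphically across the puncture [MS, Theorem 4.1.2]. On such a disc $w$ is bounded above, so it is at most its maximum on the boundary circle. These circles lie in a fixed compact set disjoint from $E$. Hence $w$ is bounded above almost everywhere near $x$.

Letting $v$ run through a basis, we obtain (5) for $f$ and $u'$. The argument of the previous step shows that $|df|$ is bounded near $x$, so $f$ extends holomorphically near $x$. Now apply (G). $\square$

**Theorem 3.2.** *Let $\Theta_j$ be smooth closed semipositive $(1,1)$-forms on $X_{t_j}$, all in the same integral class. Suppose that the masses of $\Xi_j+\Theta_j$ are bounded and that, for some $c>0$,*
$$(\Xi_j+\Theta_j)^n\ge c\,\gamma_{t_j}^n$$
*wherever $f_j$ is holomorphic. Then $X_0$ is in class $\mathcal C$.*

*Proof.* Let $f$ and $E$ be as in Proposition 3.1. We may assume that $\Theta_j$ converges weakly to a closed positive $(1,1)$-current $\Theta$ on $X_0$. Its class is integral, so it is the curvature current of a singular metric on a holomorphic line bundle $L$.

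In a chart, the hypothesis gives
$$\operatorname{tr}\big(H(\Xi_j+\Theta_j)\big)\ge c'>0$$
for every constant positive Hermitian matrix $H$ with $\det H=1$. These linear inequalities pass to the weak limit, and then to its absolutely continuous part. Using a countable dense set of matrices $H$, we conclude that $f^*\kappa_0+\Theta_{ac}$ is positive definite almost everywhere.

Choose a modification $\hat X\to X_0$, with $\hat X$ smooth, on which $f$ induces a holomorphic map $g\colon\hat X\to N:=g(\hat X)\subseteq A_0$. Keep the notation $L$ and $\Theta$ for the pull-backs. The variety $N$ is in $\mathcal C$. If $g$ is generically finite, we are done by (A).

Otherwise, since $g^*\kappa_0$ vanishes on the fibres, $\Theta_{ac}$ is positive definite on almost every vertical tangent space. By Fubini's theorem, for almost every $y\in N$, the metric restricts to the smooth fibre $\hat X_y$, and its curvature there dominates the restriction of $\Theta_{ac}$. By (B), $L$ is big on every component of such a fibre.

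Each coherent sheaf $g_*L^k$ is locally free and commutes with base change outside a proper analytic subset of $N$. Choose $y$ as above outside all these subsets. For suitable $k$, the meromorphic map $\hat X\dashrightarrow\mathbb P(g_*L^k)$ over $N$ then has rank $n$ at some point of $\hat X_y$. So it is generically finite onto its image, and (A) concludes the proof. $\square$

### 3.2. Very general fibres

**Lemma 3.3.** *For every family $\mathcal X\to\Delta$, there is a countable set $C\subset\Delta$ with the following property. If $t_0\notin C$, then every finite sequence of blow-ups of $X_{t_0}$ along submanifolds, together with any submanifold of the last blow-up, extends to a family over a neighbourhood of $t_0$.*

*Proof.* The relative Douady space of a family is second countable [F2]. Its open subset parametrizing submanifolds is thus a union of countably many connected locally closed complex manifolds. Over each of them, blow up the universal submanifold, and repeat the construction for the resulting family.

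We obtain countably many connected manifolds $S_\nu$, with holomorphic maps $S_\nu\to\Delta$, which parametrize all the data in the statement. Each map has countably many critical values, where the value of a constant map counts as critical. Let $C$ be the union of these sets. Through every point lying over $t_0\notin C$ there is a local section, and it gives the extension. $\square$

**Theorem 3.4.** *Let $U\subseteq\Delta$ be an open set of Kähler fibres, and let $t_0\in\overline U\setminus C$. If $X_{t_0}$ is in class $\mathcal C$, then it is Kähler.*

*Proof.* By (A) and Lemma 3.3, there is a family of modifications $\mu_t\colon\tilde X_t\to X_t$ over a disc $\Delta'\ni t_0$, with all $\tilde X_t$ Kähler. The cohomology of $X_t$ is then a sub-variation of Hodge structure of that of $\tilde X_t$. In particular, $\mu_t^*$ commutes with $\nabla^{1,1}$-parallel transport.

Let $C'\subset\Delta'$ be the countable set given by (D) for the family $\tilde X_t$. A segment with endpoints outside $C'$ is a limit of circular arcs with the same endpoints which avoid $C'$. Hence transport along such a segment preserves the nef cones of the $\tilde X_t$.

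Fix $s\in (U\cap\Delta')\setminus C'$ and a Kähler class $\alpha_s$ on $X_s$. Let $\alpha_t$ be its transport along the segment from $s$ to $t$; it is continuous in $t$. Choose $t_j\to t_0$ in $(U\cap\Delta')\setminus C'$. By (E), transport maps the open Kähler cone of $X_s$ into the nef cone of $X_{t_j}$, and hence into its interior. So $\alpha_{t_j}$ is Kähler. We check the hypotheses of (F) for $\alpha_{t_0}$.

***[Nefness].*** Let $V\subseteq\tilde X_{t_0}$ be irreducible of dimension $p$, and let $\omega$ be a Kähler form on $\tilde X_{t_0}$. Apply Lemma 3.3 to the blow-ups defining $\tilde X_{t_0}$, followed by an embedded resolution of $V$. We obtain families
$$V_t\longrightarrow\tilde X'_t\longrightarrow X_t$$
near $t_0$, with $\tilde X'_{t_0}=\tilde X_{t_0}$ and $V_{t_0}$ a resolution of $V$. Extend $\omega$ to Kähler forms $\omega_t$ on $\tilde X'_t$. The integral $\int_{V_t}\alpha_t\wedge\omega_t^{p-1}$ is continuous in $t$ and non-negative at each $t_j$, so it is non-negative at $t_0$. By (C) and (E), $\alpha_{t_0}$ is nef.

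***[Positivity on subvarieties].*** Let $V\subseteq X_{t_0}$ be irreducible of dimension $p>0$. In the same way, a resolution of $V$ extends to a family $V_t\to X_t$ near $t_0$, and these maps are generically immersions. Thus the constant class $[V]$ has type $(n-p,n-p)$ for $t$ near $t_0$. Since the Hodge filtration is holomorphic and $[V]$ is real, it has this type on all of $\Delta'$.

Along a parallel path, the derivative of $\alpha^p\cdot[V]$ is $p\,\alpha^{p-1}\dot\alpha\cdot[V]$, which vanishes for reasons of type. So $\alpha_t^p\cdot[V]$ is independent of $t$. It is positive at $t_j$ for large $j$, and hence at $t_0$. $\square$

## 4. Applications

### 4.1. Families with vanishing first Chern class

In the next two lemmata, $\mathcal X\to\Delta$ is a family with a split fibre, and $U$ is the connected component of the Kähler locus containing that fibre.

**Lemma 4.1.** *For every $t\in U$, the fibre is split:*
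$$X_t=T_t\times Y_{1,t}\times\dots\times Y_{r,t}\times Z_t .$$
*Locally on $U$ the factors form families. The subrings of $H^\bullet(M;\mathbb Z)$ pulled back from the factors do not depend on $t$.*

*Proof.* Among the factors of a split manifold, only the torus has holomorphic vector fields or non-zero $H^1(\mathcal O)$. By the Künneth formula, the first-order deformations of the product are the direct sum of those of the factors. The factors are unobstructed, so the product of their Kuranishi families is complete. Hence the family splits near every split fibre.

Next let $t_0\in U$ be a limit of points with split fibres. Then $\pi_1(M)$ is free abelian. Choose a split finite étale cover of $X_{t_0}$, with deck group $G$. Near $t_0$, the covering family has the form $T'_t\times N_t$, with $T'_t$ a torus and $N_t$ simply connected.

The manifold $N_t$ is the quotient of $T'_t\times N_t$ by the identity component of its automorphism group, so $G$ acts on $N_t$. If $X_t$ is split, the cover is pulled back from its torus factor, and this action is trivial. By continuity it is trivial on $N_{t_0}$. Moreover, $G$ acts trivially on $H^1$, so it acts on the Albanese torus $T'_{t_0}$ by translations. Hence $X_{t_0}=(T'_{t_0}/G)\times N_{t_0}$ is split.

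Since $U$ is connected, all its fibres are split. By uniqueness of the projections, the collection of subrings is locally constant, and hence constant. $\square$

In particular, each $Y_{i,t}$ is marked by a fixed lattice $\Lambda_i\subset H^2(M;\mathbb Z)$, and stays in one connected component of the marked moduli space. For $t\in U$, let $[\sigma_i(t)]\in\mathbb P(\Lambda_i\otimes\mathbb C)$ be its period, and put $W(t)=H^{1,0}(X_t)\subseteq H^1(M;\mathbb C)$.

The next lemma shows that the periods cannot degenerate.

**Lemma 4.2.** *Every $X_t$, for $t\in\Delta$, has trivial canonical bundle, and $dV_{X_t}$ is smooth in $t$. The maps $W$ and $[\sigma_i]$ extend holomorphically to $\Delta$. For all $t$, one has $W(t)\oplus\overline{W(t)}=H^1(M;\mathbb C)$, and $[\sigma_i(t)]$ lies in the period domain.*

*Proof.* The sheaves $\pi_*K_{\mathcal X/\Delta}$ and $\pi_*K_{\mathcal X/\Delta}^{-1}$ are torsion-free and have rank one over $U$. So they are trivial line bundles on $\Delta$. A generator of either does not vanish identically on any fibre, since it would then be divisible by some $t-t_0$. The product of the two generators is a non-zero constant on each fibre. Hence the generator $\Omega_t$ of the first sheaf vanishes nowhere.

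The class $[\Omega_t]\in H^n(M;\mathbb C)$ is holomorphic in $t$, and
$$\int_M\Omega_t\wedge\bar\Omega_t\neq0\qquad\text{for all }t\in\Delta.\tag{6}$$

Put $d=\dim Z_t$ and $2m_i=\dim Y_{i,t}$, and let $H^d_Z$ be the degree $d$ part of the complexified subring coming from $Z_t$. Consider the map
$$\big(W,[\sigma_1],\dots,[\sigma_r],[\zeta]\big)\longmapsto\big[\det W\cdot\sigma_1^{m_1}\cdots\sigma_r^{m_r}\cdot\zeta\big]$$
from $\operatorname{Gr}(\tfrac12b_1,H^1)\times\prod_i\mathbb P(\Lambda_i\otimes\mathbb C)\times\mathbb P(H^d_Z)$ to $\mathbb P(H^n(M;\mathbb C))$. By the Künneth formula and §1.3, it is composed of Plücker, Veronese, Segre and linear embeddings. So it is a closed embedding.

For $t\in U$, the line spanned by $[\Omega_t]$ is the image of the periods of the factors. By the identity theorem it lies in the image for all $t\in\Delta$. This gives the holomorphic extensions, and the equations $q_i(\sigma_i(t))=0$ persist.

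Finally, let $\tau(t)$ span $\det W(t)$. Up to a non-zero factor, the integral (6) equals
$$\int_T\tau\bar\tau\;\cdot\;\prod_i q_i(\sigma_i,\bar\sigma_i)^{m_i}\;\cdot\;\int_Z\zeta\bar\zeta .$$
None of these factors vanishes. Hence $W(t)\cap\overline{W(t)}=0$. Also $q_i(\sigma_i,\bar\sigma_i)$ is positive on $U$ and never zero, so it is positive on $\Delta$. $\square$

**Theorem 4.3.** *Let $\mathcal X\to\Delta$ be a family with a Kähler fibre with $c_1=0$. Then every fibre is in class $\mathcal C$ and has torsion canonical bundle, and the set of non-Kähler fibres is countable. If the given fibre is IHS, then every Kähler fibre is IHS, and every fibre is bimeromorphic to an IHS manifold.*

*Proof.* The properties in the first assertion descend along finite étale covers. Passing to such a cover of $\mathcal X$, we assume that the given fibre is split. Lemma 4.2 settles the claim on canonical bundles.

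Since $H^{2,0}(Z_t)=0$, statement (D) shows that the Kähler cone of $Z_t$ is independent of $t$ on a set $U'\subseteq U$ with $U\setminus U'$ countable. Fix an integral class $\ell$ in this cone. For $t\in U'$, Yau's theorem gives a Kähler form on $Z_t$ of class $\ell$ whose top power is $(\ell^d)\,dV_{Z_t}$. Let $\Theta_t$ be its pull-back to $X_t$. If $Z_t$ is a point, put $\ell=0$ and $\Theta_t=0$.

***[A comparison family].*** Fix $t_0\in\Delta$. By Lemma 4.2, the quotients $W(t)^*/H_1(M;\mathbb Z)$ form a family of tori, which agrees with $T_t$ over $U$.

By Lemma 4.2 and (H), there is a marked IHS manifold with period $[\sigma_i(t_0)]$ in the same component as the $Y_{i,t}$. Pulling back its Kuranishi family, we obtain marked manifolds $Y'_{i,t}$ with periods $[\sigma_i(t)]$, for $t$ near $t_0$. Put
$$A_t:=\big(W(t)^*/H_1(M;\mathbb Z)\big)\times Y'_{1,t}\times\dots\times Y'_{r,t},$$
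and choose a smooth family of product Kähler forms $\kappa_t$ on $A_t$. Through the markings,
$$a(t):=[\kappa_t]+\ell$$
is a smooth map to $H^2(M;\mathbb R)$, defined on a full neighbourhood of $t_0$.

***[Mass and volume].*** Let $t\in U'$ be close to $t_0$. By (H), we have cycles $\Gamma_i\subset Y_{i,t}\times Y'_{i,t}$ and bimeromorphic maps $Y_{i,t}\dashrightarrow Y'_{i,t}$. Composing with the projections gives a meromorphic map $f_t\colon X_t\dashrightarrow A_t$.

Pulling back the Kähler form of $Y'_{i,t}$ through the effective cycle $\Gamma_i$ gives a closed positive current. It has the class prescribed by the markings, and it dominates the pull-back through the graph component. Adding these currents, the form on the torus, and $\Theta_t$, we obtain a closed positive current $R_t$ with
$$[R_t]=a(t),\qquad R_t\ge f_t^*\kappa_t+\Theta_t .\tag{7}$$

Near $t_0$ we have $\kappa_t^{n-d}\ge c\,dV_{A_t}$, with $c>0$ independent of $t$. Bimeromorphic maps preserve the measures $dV$. So, wherever $f_t$ is holomorphic,
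$$(f_t^*\kappa_t+\Theta_t)^n=\binom nd f_t^*\kappa_t^{\,n-d}\wedge\Theta_t^d\ \ge\ c'\,dV_{X_t}\ \ge\ c''\gamma_t^n ,\tag{8}$$
with positive constants independent of $t$. By (7), (8) and Theorem 3.2, we conclude:

$(\ast)$ *If $t_0$ satisfies either hypothesis of Corollary 2.2, then $X_{t_0}$ is in class $\mathcal C$.*

***[The Kähler locus].*** Fibres over $\partial U$ are not Kähler, since $U$ is a connected component of the open Kähler locus. Suppose that $t_0\in\partial U\setminus(C\cup D)$. Then $X_{t_0}$ is in class $\mathcal C$ by $(\ast)$, and Kähler by Theorem 3.4, a contradiction.

Hence $\partial U$ is countable, and $\Delta\setminus\partial U$ is connected. The set $U$ is non-empty, open and closed in $\Delta\setminus\partial U$, so $U=\Delta\setminus\partial U$. In particular $U'$ is dense in $\Delta$. The second hypothesis of Corollary 2.2 now holds at every point, and $(\ast)$ shows that every fibre is in class $\mathcal C$.

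***[The IHS case].*** No cover is needed here, and the Kähler fibres are IHS by Lemma 4.1. Each $f_t$ is bimeromorphic, so $f_t^*dV_{A_t}=dV_{X_t}$. The limit map $f\colon X_{t_0}\dashrightarrow A_{t_0}$ of Proposition 3.1 satisfies the same identity off $E$. Integrating shows that $f$ has degree one. $\square$

### 4.2. Deformations in the large

**Theorem 4.4.** *Let $M$ be a compact connected manifold. In the space of complex structures on $M$, with the $C^\infty$ topology, let $\mathcal K$ be the closure of the set of Kähler structures with $c_1=0$. Then $\mathcal K$ is open, and all its members are in class $\mathcal C$.*

*Consequently, every deformation in the large of a Kähler manifold $X$ with $c_1=0$ is in class $\mathcal C$, satisfies the $\partial\bar\partial$-Lemma, attains equality in (1), and has the same Hodge, Bott-Chern and Aeppli numbers as $X$.*

*Proof.* First consider a family over a connected complex manifold $B$, with one Kähler fibre with $c_1=0$. If a coordinate ball contains a Kähler point, apply Theorem 4.3 to the complex lines through that point. It follows that the closure of the Kähler locus is open, and hence is all of $B$. It also follows that every fibre occurs in a family over a disc satisfying the hypothesis of Theorem 4.3.

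Now let $J\in\mathcal K$, and let $S$ be the Kuranishi space of $X'=(M,J)$. Every complex structure close to $J$ is isomorphic to a fibre over a point of $S$ close to the origin [Ku]. Hence some irreducible component of $S$ through the origin carries a Kähler fibre with $c_1=0$. Apply the previous paragraph to a resolution of that component. We find that $X'$ is in class $\mathcal C$ and has torsion canonical bundle.

Choose a finite Galois étale cover of $X'$ with trivial canonical bundle. It is in class $\mathcal C$, so it satisfies the $\partial\bar\partial$-Lemma, and its deformations are unobstructed [P3]. For an invariant metric, the Kuranishi obstruction map of $X'$ is a restriction of that of the cover, so it vanishes too.

Thus $S$ is smooth, and by the first paragraph its Kähler fibres are dense. Since $\mathcal K$ is invariant under diffeomorphisms, it contains a neighbourhood of $J$.

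So $\mathcal K$ is open and closed, and it contains every deformation in the large of each of its members. The $\partial\bar\partial$-Lemma holds by (A), and equality in (1) holds by [AT1, AT2]. On $S$, each Bott-Chern and Aeppli number is upper semicontinuous, while the sums in (1) are constant. Hence each is locally constant. Under the $\partial\bar\partial$-Lemma these numbers equal the Hodge numbers. $\square$

### 4.3. Irreducible holomorphic symplectic manifolds

**Corollary 4.5.** *Every deformation in the large of an IHS manifold is bimeromorphic to an IHS manifold.*

*Proof.* Repeat the proof of Theorem 4.4 with the closure of the set of IHS structures in place of $\mathcal K$. Small deformations of IHS manifolds are IHS, and Theorem 4.3 shows that IHS fibres are dense in any family over a disc containing one. So this closure is again open. Each of its members occurs in a family over a disc with an IHS fibre, and the last assertion of Theorem 4.3 applies. $\square$
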